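# Poincaré inequalities force the Muckenhoupt $A_\infty$ condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a measure on $\mathbb R^n$, or on a Carnot group, is doubling and supports some Poincaré inequality if and only if it is a Muckenhoupt $A_\infty$ weight. On any closed subset of Euclidean space that carries such a measure, all such measures form exactly one $A_\infty$ class. Each of them also has a corona decomposition, with no assumption of Ahlfors regularity. These results follow from a Carleson estimate for integration by parts that holds in every doubling space with a Poincaré inequality.

## 1. Introduction

Let $(X,d)$ be a complete metric space with more than one point. Write $\langle f\rangle_E$ for the $\mu$-average of $f$ over $E$, and $\operatorname{Lip}f$ for the pointwise upper Lipschitz constant. A Borel measure $\mu$ is *$p$-admissible* if $0<\mu(2B)\le D\mu(B)<\infty$ and
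$$\big\langle |f-\langle f\rangle_B|\big\rangle_B\le C_P\,r\,\big\langle(\operatorname{Lip}f)^p\big\rangle_{\lambda B}^{1/p}$$
for all balls $B$ of radius $r$ and all Lipschitz $f$. Here $\lambda\ge1$. We call $\mu$ *admissible* if this holds for some $1\le p<\infty$, and we call $(p,D,C_P,\lambda)$ its *data*.

For doubling measures $\mu,\nu$, write $\nu\in A_\infty(\mu)$ if there are $C,\theta>0$ with
$$\frac{\nu(E)}{\nu(B)}\le C\Big(\frac{\mu(E)}{\mu(B)}\Big)^\theta,\qquad \frac{\mu(E)}{\mu(B)}\le C\Big(\frac{\nu(E)}{\nu(B)}\Big)^\theta \tag{1.1}$$
for all balls $B$ and Borel sets $E\subset B$. When $\mu$ is Lebesgue measure, this says that $\nu=w\,dx$ with $w\in\bigcup_s A_s$.

### Previous results

Poincaré inequalities self-improve as Muckenhoupt weights do [KZ]. Eriksson-Bique [EB] explained this by characterizing them through an $A_p$-type condition along curves. We ask whether an admissible measure must actually be a Muckenhoupt weight.

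- $A_p$ weights are $p$-admissible [FKS, HKM], and Muckenhoupt weights preserve admissibility [Bj].
- On $\mathbb R$, Björn, Buckley and Keith [BBK] proved the converse: $p$-admissible measures are $A_p$ weights.
- For $n\ge2$, the best general result I know is the qualitative statement $\mu\ll\mathcal L^n$. It follows from the theorems of Cheeger [Ch], Alberti–Marchese [AM] and De Philippis–Rindler [DR]. On Carnot groups, measures for which Pansu's theorem holds are absolutely continuous [DMMPR].
- Quantitative non-concentration estimates are known for planar measures with given transversal curve decompositions [BO], and for measures satisfying a first-order PDE [DGPR].
- Azzam [Az] proved that an Ahlfors $s$-regular subset of $\mathbb R^N$ on which $\mathcal H^s$ is $s$-admissible, with $s\ge2$ an integer, is uniformly rectifiable. Merlo [Me] recently derived uniform rectifiability of Ahlfors regular measures from quantitative differentiability.
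- Schioppa [Sc] constructed a metric space carrying a continuum of mutually singular admissible measures. So some geometric hypothesis is necessary.

### New results

**Theorem A.** *Let $\mathbb G$ be $\mathbb R^n$, or any Carnot group with its Carnot–Carathéodory metric, and let $m$ be Haar measure. A measure $\mu$ on $\mathbb G$ is admissible if and only if $\mu\in A_\infty(m)$. The $A_\infty$ constants depend only on $\mathbb G$ and the data.*

Thus every admissible measure on $\mathbb R^n$ has an almost everywhere positive density $w$ that satisfies a reverse Hölder inequality. Moreover $\log w\in\mathrm{BMO}$, and some negative power of $w$ is locally integrable.

The class $A_\infty$ cannot be replaced by $A_s$ with $s=s(n,p)$. For $n\ge2$ and $p>1$, all weights $|x|^\alpha$ with $\alpha>-n$ are $p$-admissible [HKM].

**Theorem B.** *Let $X\subset\mathbb R^N$ be closed, and let $\mu$ be admissible on $X$. A measure $\nu$ on $X$ is admissible if and only if $\nu\in A_\infty(\mu)$. The $A_\infty$ constants depend only on $N$ and the data of $\mu$ and $\nu$.*

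By bi-Lipschitz invariance, Schioppa's phenomenon therefore cannot occur in any space that embeds bi-Lipschitzly in some $\mathbb R^N$.

Theorem B rests on a structure theorem, which needs some notation. By [HK], a doubling metric space has nested Borel partitions $\mathcal D_j$ into *cubes*, with
$$\tfrac13B_Q\subset Q\subset 2B_Q,\qquad B_Q=B(x_Q,\ell(Q)),\qquad \ell(Q)=16^{-j}\quad(Q\in\mathcal D_j).$$
The cubes do not depend on the measure. We use only generations with $16^{-j}\le\operatorname{diam}X$. For $Q\subset R$, put $[Q,R]=\{P:Q\subset P\subset R\}$.

Numbers $c_Q\ge0$ are *$\mu$-Carleson* if $\sum_{Q\subset R}c_Q\mu(Q)\le C\mu(R)$ for every cube $R$. A family of cubes is $\mu$-Carleson if its indicator function is.

If $X\subset\mathbb R^N$, call $Q$ *$\varepsilon$-flat with plane $V_Q$* if $V_Q$ is a linear subspace and, in the Euclidean ball $B(x_Q,\ell(Q)/\varepsilon)$, every point of either set $X$, $x_Q+V_Q$ is within $\varepsilon\ell(Q)$ of the other set. Let $\pi_Q$ be the orthogonal projection onto $V_Q$.

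**Theorem C.** *Let $\mu$ be admissible on a closed set $X\subset\mathbb R^N$, and let $0<\varepsilon\le10^{-3}$. For every cube $Q_0$ there is a $\mu$-Carleson family $\mathcal C$ such that each subcube $Q\notin\mathcal C$ of $Q_0$ is $\varepsilon$-flat with a plane $V_Q$. Moreover, if $Q\subset R\subset Q_0$ and $[Q,R]\cap\mathcal C=\emptyset$, then*
$$\|\pi_Q-\pi_R\|\le\varepsilon,\qquad C^{-1}\frac{\mu(R)}{\ell(R)^k}\le\frac{\mu(Q)}{\ell(Q)^k}\le C\frac{\mu(R)}{\ell(R)^k},\qquad k=\dim V_R.$$
*All constants depend only on $N$, $\varepsilon$ and the data.*

The dimension $k$ must be allowed to vary. Length measure on the grid $(\mathbb R\times\mathbb Z)\cup(\mathbb Z\times\mathbb R)$ is admissible. It is two-dimensional at large scales and one-dimensional at small scales.

**Corollary D.** *Suppose that a closed Ahlfors $s$-regular set $X\subset\mathbb R^N$ carries some admissible measure, with any exponent. Then $s$ is an integer, $X$ is uniformly rectifiable, and the admissible measures on $X$ are exactly $A_\infty(\mathcal H^s|_X)$.*

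### Method

By duality, the Poincaré inequality gives a flow with prescribed mean direction $e$ that is divergence free away from two points. This is a dual form of the connectivity in [EB]; compare [FO]. On a fixed fraction of the measure, the averages of the flow keep a positive component along $e$ at every scale.

On that set, the martingale square function of the flow controls the failure of integration by parts in directions near $e$. We treat the directions separately, so we never need several flows that are independent at the same points.

The principle that divergence constraints force absolute continuity comes from [DR]. Square function criteria for $A_\infty$ go back to [FKP, Bu], and corona decompositions to David and Semmes [DS].

## 2. Preliminaries

Let $\mu$ be admissible. Implicit constants depend on the data, on $N$ or $\mathbb G$, and on the parameters of the statement being proved.

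The space $X$ is proper and quantitatively quasiconvex ([Ke, Theorem 2], [BB, Theorem 4.32]). Since it is connected, [BB, Corollary 3.8] gives $\gamma>0$ with
$$\mu(B(x,tr))\lesssim t^\gamma\mu(B(x,r))\qquad(0<t<1,\ r\le\operatorname{diam}X).\tag{2.1}$$
After decreasing $\gamma$, cubes have small boundaries:
$$\mu\{x\in Q:\operatorname{dist}(x,X\setminus Q)\le t\ell(Q)\}\lesssim t^\gamma\mu(Q).\tag{2.2}$$
Indeed, the child of a cube $P$ containing $x_P$ has measure $\gtrsim\mu(P)$ and distance at least $\ell(P)/12$ from $X\setminus P$. The set in (2.2) avoids this child whenever $P\subset Q$ and $\ell(P)>12t\ell(Q)$.

We increase $p$ so that $p>2$ and $2^p>D$, and put $q=p/(p-1)$. Telescoping over shrinking balls, and summing $\sum_i2^{-i}D^{i/p}$, gives Morrey's inequality
$$|f(y)-f(z)|\lesssim r\,\langle(\operatorname{Lip}f)^p\rangle_{B(z,2\lambda r)}^{1/p}\qquad(y\in B(z,r)).\tag{2.3}$$

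The next four lemmas are standard. For the first two, compare [DS] and [CF].

**Lemma 2.1.** *Let $c_Q\ge0$. Suppose that each $R$ with $c_R>0$ contains a set $G$ with $\mu(G)\ge\eta\mu(R)$ such that $\sum_{Q:\,x\in Q\subset R}c_Q\le A$ for all $x\in G$. Then $(c_Q)$ is $\mu$-Carleson with constant $A/\eta$.*

*Proof.* We may assume that only finitely many $c_Q$ are nonzero. Let $C$ be the best Carleson constant.

If $c_R>0$, the maximal cubes $P\subset R$ with $\sum_{Q\in[P,R]}c_Q>A$ miss $G$. The cubes not contained in any such $P$ contribute at most $A\mu(R)$. Hence
$$\sum_{Q\subset R}c_Q\mu(Q)\le(A+C(1-\eta))\mu(R).$$
This extends to every $R$ by passing to its maximal subcubes with $c_Q>0$. So $C\le A+C(1-\eta)$. ∎

**Lemma 2.2.** *Let $\mu,\nu$ be any finite Borel measures on a cube $Q_0$ that are dyadically doubling: each proper subcube has positive mass, comparable to that of its parent. Put $\rho(Q)=\nu(Q)/\mu(Q)$. Either condition below implies (1.1), quantitatively, for all cubes $R\subset Q_0$ in place of $B$.*

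*(a) There are $\alpha,\beta\in(0,1)$ such that, for $E\subset R\subset Q_0$, $\nu(E)\ge\alpha\nu(R)$ implies $\mu(E)\ge\beta\mu(R)$.*

*(b) There is a $\nu$-Carleson family $\mathcal B$ such that $|\log(\rho(Q)/\rho(R))|\lesssim1+\#(\mathcal B\cap[Q,R])$ for all $Q\subset R\subset Q_0$.*

*Proof.* By outer regularity, $\nu\le t\mu$ on any Borel set $G\subset R$ such that $\rho(Q)\le t$ for all $Q\subset R$ meeting $G$.

Assume (a). The maximal cubes $Q\subset R$ with $\rho(Q)>2\rho(R)/\beta$ have total $\mu$-measure at most $\beta\mu(R)/2$. Their total $\nu$-measure is therefore less than $\alpha\nu(R)$. By dyadic doubling they satisfy $\rho(Q)\le L\rho(R)$, for a constant $L\ge2/\beta$. Iterating $n$ times gives
$$\nu(E)/\nu(R)\le\alpha^n+L^n\mu(E)/\mu(R).$$
Optimizing in $n$ gives the first inequality in (1.1). By taking complements, (a) also holds with the measures interchanged and with constants $(1-\beta/2,1-\alpha)$. This gives the second inequality.

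Assume (b). By Chebyshev's inequality, there is a subset of $R$ of $\nu$-measure at least $\frac34\nu(R)$ whose points lie in boundedly many cubes of $\mathcal B$ inside $R$. On this subset $\nu\lesssim\rho(R)\mu$. Hence (a) holds with $\alpha=1/2$. ∎

For doubling measures, (1.1) on all cubes implies (1.1) on all balls. Indeed, a ball is covered by boundedly many cubes of comparable size.

**Lemma 2.3.** *If $\mu$ is admissible and $\nu\in A_\infty(\mu)$, then $\nu$ is admissible.*

*Proof.* Let $s>1/\theta$. Applying (1.1) to the level sets of $g\ge0$ gives $\langle g\rangle_B\lesssim(\nu(B)^{-1}\int_Bg^s\,d\nu)^{1/s}$. Use this in (2.3) with $g=(\operatorname{Lip}f)^p$. ∎

Haar measure on $\mathbb G$ is admissible [Je]. So Lemma 2.3 proves the "if" parts of Theorems A and B.

**Lemma 2.4.** *Fix a cube $R$ and $K\ge2$. For each $Q\subset R$, let $F_Q:X\to\mathbb R^N$ be $\ell(Q)^{-1}$-Lipschitz, bounded by $1$, and zero outside $KB_Q$. Put $\xi_Q=\mu(Q)^{-1}\int F_Q\,d\mu$ and $h_Q=F_Q-\xi_Q1_Q$. For $v\in L^q(\mu;\mathbb R^N)$ vanishing outside $R$, define*
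$$Sv=\Big(\sum_{Q\subset R}\Big|\frac1{\mu(Q)}\int v\cdot h_Q\,d\mu\Big|^21_Q\Big)^{1/2}.$$
*Then $\|Sv\|_q\lesssim\|v\|_q$.*

*Proof.* Let $R\in\mathcal D_{j_0}$, and let $E_j$ be conditional expectation with respect to $\mathcal D_j$. Write $v=\sum_{j\ge j_0}\Delta_jv$, where $\Delta_{j_0}=E_{j_0}$ and $\Delta_j=E_j-E_{j-1}$ for $j>j_0$. Let $\mathcal M$ be the uncentered maximal operator, and put
$$Z_{j,n}=\bigcup_{P\in\mathcal D_j}\{x\in P:\operatorname{dist}(x,X\setminus P)\le2K16^{-j-n}\}.$$
For $x\in Q\in\mathcal D_i$, we estimate $\mu(Q)^{-1}|\int\Delta_jv\cdot h_Q\,d\mu|$.

If $j>i$, then on each cube of $\mathcal D_{j-1}$ the function $\Delta_jv$ has mean zero and $h_Q$ oscillates by $\lesssim16^{i-j}$. This gives the bound $C16^{i-j}\mathcal M(\Delta_jv)(x)$.

If $j\le i$, recall that $\int h_Q\,d\mu=0$. So the integral vanishes unless $KB_Q$ meets two cubes of $\mathcal D_j$. In that case $KB_Q\subset Z_{j,i-j}$, and we get the bound $C\mathcal M(1_{Z_{j,i-j}}\Delta_jv)(x)$.

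The Fefferman–Stein inequality on doubling spaces [GLY] now gives
$$\|Sv\|_q\lesssim\Big\|\Big(\sum_j|\Delta_jv|^2\Big)^{1/2}\Big\|_q+\sum_{n\ge0}\Big\|\Big(\sum_j1_{Z_{j,n}}|\Delta_jv|^2\Big)^{1/2}\Big\|_q.$$
By Burkholder's inequality, these square functions are bounded on every $L^s$, $1<s<\infty$, uniformly in $n$. Since $\Delta_jv$ is constant on the cubes of $\mathcal D_j$, (2.2) shows that the $n$-th one has $L^2$ operator norm $\lesssim16^{-\gamma n/2}$. By interpolation, its $L^q$ operator norm also decays geometrically. ∎

## 3. Quantitative integration by parts

In this section $\mu$ is admissible on an arbitrary complete space $X$, and $\phi:X\to\mathbb R^N$ is $1$-Lipschitz.

A *pair* $(f,F)$ consists of a Lipschitz function $f$ and a bounded Borel map $F:X\to\mathbb R^N$ such that, at every $x$,
$$f(y)-f(x)=F(x)\cdot(\phi(y)-\phi(x))+o(d(x,y))\qquad(y\to x).$$
Pairs form a vector space and satisfy $\operatorname{Lip}f\le|F|$. For each $e\in\mathbb R^N$, $(e\cdot\phi,e)$ is a pair.

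Put $\kappa=1/(6\lambda)$, and define the seminorm
$$|\xi|_Q=\ell(Q)^{-1}\sup_{y\in\kappa B_Q}|\xi\cdot(\phi(y)-\phi(x_Q))|\le|\xi|.$$
A *$K$-test pair for $Q$* is a pair that vanishes outside $KB_Q$, with $F$ bounded by $1$ and $\ell(Q)^{-1}$-Lipschitz. Its *mean* is $\mu(Q)^{-1}\int F\,d\mu$. Define
$$a_{K,\delta}(Q)=\sup\{|\xi|:\ \xi\text{ is the mean of a $K$-test pair for $Q$, and }|\xi|_Q\ge\delta|\xi|\}.$$
This measures the failure of the identity $\int\nabla f\,d\mu=0$ in directions in which $\phi(Q)$ is spread out.

**Theorem 3.1.** *For all $K\ge2$ and $\delta>0$, the numbers $a_{K,\delta}(Q)^2$ are $\mu$-Carleson. The constant depends only on $K,\delta,N$ and the data.*

We first construct the flows.

**Lemma 3.2.** *For each $\delta>0$ there are $\eta,H>0$ with the following property. Suppose that $|e|=1$ and $|e|_R\ge\delta$. Then there are a vector field $v$ vanishing outside $R$, a two-point set $Z\subset R$, and a set $G\subset R$ with $\mu(G)\ge\eta\mu(R)$, such that:*

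1. *$\langle|v|^q\rangle_R\le H^q$, and $\int F\cdot v\,d\mu=0$ for every pair with $f|_Z=0$.*
2. *If $Q\subset R$ meets $G$, then $\langle v\rangle_Q\cdot e\ge\frac12$ and $\int_{3B_Q}|v|^q\,d\mu\le H^q\mu(Q)$. In particular $|\langle v\rangle_Q|\le H$.*
3. *For each $K$ and $x\in G$, at most $C(K,H)$ cubes $Q$ with $x\in Q\subset R$ satisfy $KB_Q\cap Z\ne\emptyset$.*

*Proof.* Choose $y\in\kappa B_R$ such that $t=e\cdot(\phi(y)-\phi(x_R))$ has $|t|\ge\delta\ell(R)/2$. Let $Z=\{x_R,y\}$. Since $2\lambda\kappa B_R\subset R$, (2.3) shows that
$$F|_R\longmapsto\mu(R)\,\frac{f(y)-f(x_R)}t$$
is a well-defined linear functional on a subspace of $L^p(R,\mu;\mathbb R^N)$. Its norm is $\lesssim\delta^{-1}\mu(R)^{1/q}$. By the Hahn–Banach theorem it is represented by a field $v$ with $\langle|v|^q\rangle_R\lesssim\delta^{-q}$. This proves (1). The pair $(e\cdot\phi,e)$ gives $\langle v\rangle_R\cdot e=1$.

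Obtain $G_0$ by removing from $R$ the maximal subcubes with $\langle v\rangle_Q\cdot e<\frac12$. Then $\int_{G_0}v\cdot e\,d\mu\ge\mu(R)/2$. By Hölder's inequality, $\mu(G_0)\ge2\eta\mu(R)$ with $\eta\approx\delta^p$.

Now remove the points where $\mathcal M(|v|^q)>H_1$ or $\operatorname{dist}(\cdot,Z)<\ell(R)/H_1$. By the weak $(1,1)$ inequality and (2.1), these have measure at most $\eta\mu(R)$ if $H_1$ is large. Let $G$ be the remaining set. Then (2) holds for a suitable $H\ge H_1$. A cube as in (3) satisfies $(K+2)\ell(Q)\ge\ell(R)/H$, which proves (3). ∎

*Proof of Theorem 3.1.* For each $Q$ choose a test pair $(f_Q,F_Q)$ whose mean $\xi_Q$ satisfies
$$|\xi_Q|\ge\tfrac12a_{K,\delta}(Q),\qquad|\xi_Q|_Q\ge\delta|\xi_Q|.$$
By doubling, $|\xi_Q|\lesssim1$.

Take $\eta,H$ from Lemma 3.2 for $\delta/2$. Cover the unit sphere by finitely many caps of radius $\min(\delta/2,1/(4H))$. Fix one cap, with center $e$. Let $\mathcal Q$ be the family of cubes for which $\xi_Q\neq0$ and $\xi_Q/|\xi_Q|$ lies in this cap. It suffices to show that the numbers $|\xi_Q|^21_{\mathcal Q}(Q)$ are Carleson.

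Let $R\in\mathcal Q$. Then $|e|_R\ge\delta/2$, so Lemma 3.2 gives $v,Z,G$. If $Q\in\mathcal Q$ lies in $R$ and meets $G$, then
$$\langle v\rangle_Q\cdot\xi_Q\ge\Big(\frac12-\frac14\Big)|\xi_Q|.$$
If also $KB_Q\cap Z=\emptyset$, then $\int v\cdot F_Q\,d\mu=0$. In the notation of Lemma 2.4, it follows that
$$\tfrac14|\xi_Q|\le\langle v\rangle_Q\cdot\xi_Q=-\frac1{\mu(Q)}\int v\cdot h_Q\,d\mu.$$
Together with Lemma 3.2(3), this gives
$$\sum_{Q\in\mathcal Q:\ x\in Q\subset R}|\xi_Q|^2\le C+16\,Sv(x)^2\qquad(x\in G).$$
By Lemma 2.4 and Chebyshev's inequality, $Sv\lesssim1$ on a subset of $G$ of measure at least $\eta\mu(R)/2$. Lemma 2.1 completes the proof. ∎

We will use the following elementary fact in both applications.

**(Div)** *If $h\in C_c^r((-1,1)^k)$ has integral zero, then $h=\sum_l\partial_lg_l$ with $g_l\in C^r_c((-1,1)^k)$ and $\|g_l\|_{C^r}\lesssim\|h\|_{C^r}$.*

To see this, fix a smooth bump $b$ on $(-1,1)$ with integral one. Put $\bar h(x')=\int h(t,x')\,dt$ and $g_1=\int_{-1}^{x_1}(h(t,x')-b(t)\bar h(x'))\,dt$. Then apply induction on $k$ to $\bar h$.

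## 4. Proof of Theorem A

Let $\mu$ be admissible on $\mathbb G$. Let $Y_1,\dots,Y_N$ be an orthonormal left-invariant horizontal frame, and let $\phi$ be the corresponding first-layer coordinates. Write $\nabla=(Y_1,\dots,Y_N)$ and $\operatorname{div}W=\sum_lY_lW_l$. On $\mathbb R^n$ these are the usual operators and $\phi$ is the identity.

For $f\in C_c^\infty$, $(f,\nabla f)$ is a pair. Also $|\xi|_Q=\kappa|\xi|$. Let $a=a_{K,\kappa}$, where $K$ is large depending on $\mathbb G$. If $W$ is smooth and supported in $KB_P$, with $|\nabla W|\lesssim1$ and $|\nabla^2W|\lesssim\ell(P)^{-1}$, then by the definition of $a$,
$$\Big|\int\operatorname{div}W\,d\mu\Big|\lesssim a(P)\mu(P).\tag{4.1}$$

Every $h\in C_c^\infty$ with $\int h\,dm=0$ equals $\operatorname{div}W$ for some $W\in C_c^\infty$, whose support and derivatives are controlled by those of $h$. Indeed, apply (Div) in exponential coordinates and rewrite the resulting vector field in a left-invariant frame. Each field in that frame is divergence free and is a linear combination of products of the $Y_l$. Integration by parts also gives $\int W\,dm=-\int\phi h\,dm$.

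Let $(h*u)(x)=\int h(y)u(y^{-1}x)\,dm(y)$, so that $Y_l(h*u)=h*Y_lu$. Write $u_j$ for the $L^1$-normalized dilate of $u$ at scale $16^{-j}$. Fix a smooth $\omega\ge0$ supported in the unit ball, with $\int\omega\,dm=1$ and $\omega(x^{-1})=\omega(x)$. Then $\int\phi\,\omega_j\,dm=0$. Hence $\omega_1-\omega_0=\operatorname{div}\Psi$ with $\Psi\in C_c^\infty$ and $\int\Psi\,dm=0$.

Fix $Q\in\mathcal D_i$ and a child $Q'$, and put
$$h=1_{Q'}-\frac{m(Q')}{m(Q)}1_Q.$$
For $j\ge i$, let $\partial_jQ$ consist of those $P\in\mathcal D_j$ for which $KB_P$ meets $Q$ but is not contained in a child of $Q$. Then $Q\in\partial_iQ$. Applying (2.2) to the boundedly many cubes of $\mathcal D_{i+1}$ near $Q$ gives
$$\sum_{P\in\partial_jQ}\mu(P)\lesssim16^{-\gamma(j-i)}\mu(Q).\tag{4.2}$$
By (2.2), we also have $h*\omega_j\to h$ boundedly and $\mu$-almost everywhere. Therefore
$$\int h\,d\mu=\int h*\omega_i\,d\mu+\sum_{j\ge i}\int\operatorname{div}\big(16^{-j}h*\Psi_j\big)\,d\mu.$$

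The function $h*\omega_i$ has $m$-integral zero and is supported in $3B_Q$. After rescaling $B_Q$ to the unit ball, its derivatives of each order are uniformly bounded. So (4.1) bounds the first term by $Ca(Q)\mu(Q)$.

For the $j$-th term, take a smooth partition of unity $(\chi_P)_{P\in\mathcal D_j}$ subordinate to the balls $3B_P$, with $|\nabla^r\chi_P|\lesssim16^{jr}$ for $r\le2$. Estimate (4.1) applies to each field $16^{-j}\chi_P\,(h*\Psi_j)$. Since $\int\Psi\,dm=0$, this field vanishes if $h$ is constant on $KB_P$. In particular it vanishes unless $P\in\partial_jQ$. Thus
$$b(Q):=\max_{Q'}\Big|\frac{\mu(Q')}{\mu(Q)}-\frac{m(Q')}{m(Q)}\Big|\lesssim\frac1{\mu(Q)}\sum_{j\ge i}\sum_{P\in\partial_jQ}a(P)\mu(P).$$
By Cauchy–Schwarz and (4.2),
$$b(Q)^2\mu(Q)\lesssim\sum_{j\ge i}16^{-\gamma(j-i)/2}\sum_{P\in\partial_jQ}a(P)^2\mu(P).$$
Each $P$ occurs for boundedly many $Q$ of each generation. When $Q\subset R$, all these $P$ lie in boundedly many cubes near $R$, of the same generation as $R$. Theorem 3.1 therefore gives
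$$\sum_{Q\subset R}b(Q)^2\mu(Q)\lesssim\mu(R).\tag{4.3}$$

Normalize $\mu(R)=m(R)=1$. Probability vectors satisfy $\sum s_l\log(s_l/t_l)\le\sum(s_l-t_l)^2/t_l$. Apply this to the children of each cube, use $m(Q')\approx m(Q)$, and telescope. By (4.3),
$$\sum_{P\in\mathcal D_j,\ P\subset R}\mu(P)\log\frac{\mu(P)}{m(P)}\le C\qquad\text{for all }j.$$
If $E\subset R$ is a union of cubes of one generation, the log-sum inequality gives
$$\mu(E)\log\frac1{m(E)}\le C+\log2.$$
Every Borel set $E\subset R$ can be approximated by such unions in $(\mu+m)$-measure. Hence $\mu(E)\ge\frac12$ implies $m(E)\ge\frac14e^{-2C}$. Lemma 2.2(a) gives $\mu\in A_\infty(m)$. ∎

## 5. Proof of Theorem C

Now $X\subset\mathbb R^N$, $\phi$ is the inclusion, and the balls $KB_Q$ are subsets of $X$.

Suppose that $Q,Q'$ are $\varepsilon$-flat with $\varepsilon\le10^{-3}$, and that they are equal or are parent and child. Directly from the definition, every unit vector in either plane is within $3\varepsilon$ of the other plane. So $\dim V_Q$ depends only on $Q$ and is constant along chains of flat cubes. It is positive, because $X$ is connected and $\ell(Q)\le\operatorname{diam}X$.

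### Step 1. Most cubes are flat

**Lemma 5.1.** *For every $\varepsilon>0$, the cubes that are not $\varepsilon$-flat form a Carleson family.*

*Proof.* By Theorem 3.1, it suffices to find an integer $i$, depending only on $\varepsilon$, $N$ and the data, such that $a_{i,1/i}(Q)\le1/i$ implies that $Q$ is $\varepsilon$-flat.

If there is none, take counterexamples $(X_i,\mu_i,Q_i)$. Normalize them so that $x_{Q_i}=0$ and $\ell(Q_i)=\mu_i(Q_i)=1$. By uniform doubling, along a subsequence $\mu_i\to\mu_\infty$ weakly and $X_i\to X_\infty=\operatorname{supp}\mu_\infty$ locally in the Hausdorff sense. The set $X_\infty$ is connected, by uniform quasiconvexity. Let $V$ be the linear span of $X_\infty\cap B(0,\kappa)$.

Let $f\in C_c^\infty(\mathbb R^N)$ satisfy $|\nabla f|,|\nabla^2f|\le1$. The means $\xi_i=\int\nabla f\,d\mu_i$ converge to $\xi=\int\nabla f\,d\mu_\infty$. If $\xi$ were not orthogonal to $V$, we would have $|\xi_i|_{Q_i}\ge|\xi_i|/i$ for large $i$. Then $|\xi_i|\le1/i$ and $\xi=0$, a contradiction.

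Thus $\mu_\infty$ and $X_\infty$ are invariant under translations by $V$. Since $0\in X_\infty\cap B(0,\kappa)\subset V$, the subspace $V$ is an open and closed subset of $X_\infty$. Hence $X_\infty=V$, and $Q_i$ is $\varepsilon$-flat for large $i$. This is a contradiction. ∎

### Step 2. The planes rarely turn

Put $\operatorname{wid}_Q(e)=\ell(Q)^{-1}\sup_{y\in3B_Q}|e\cdot(y-x_Q)|$. Note that $\operatorname{wid}_Q(e)\ge|e|_Q$.

**Lemma 5.2.** *For each $\delta>0$ there is $\delta'\in(0,\delta)$ such that, for each unit vector $e$, some Carleson family $\mathcal C_e$ has the following property. If $Q\subset R$, $|e|_R\ge\delta$ and $[Q,R]\cap\mathcal C_e=\emptyset$, then $\operatorname{wid}_Q(e)\ge\delta'$.*

*Proof.* Call $R$ *wide* if $|e|_R\ge\delta$. For a wide cube $R$, take $v,Z,G=G(R)$ from Lemma 3.2. Suppose that $Q\subset R$ meets $G$ and that $3B_Q\cap Z=\emptyset$.

For $0<t<1$, choose a smooth function $0\le\chi\le1$ that equals $1$ on $Q$, is supported in the $t\ell(Q)$-neighborhood of $Q$, and has $|\nabla\chi|\lesssim1/(t\ell(Q))$. By (2.2) for the neighbors of $Q$, we have $\mu(\{\chi\ne0\}\setminus Q)\lesssim t^\gamma\mu(Q)$. So for a fixed small $t$, Hölder's inequality gives
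$$\int\chi\,e\cdot v\,d\mu\ge\big(\tfrac12-CHt^{\gamma/p}\big)\mu(Q)\ge\tfrac14\mu(Q).$$
Apply Lemma 3.2(1) to $f(y)=\chi(y)\,e\cdot(y-x_Q)$. It shows that the left side equals
$$-\int e\cdot(y-x_Q)\,\nabla\chi\cdot v\,d\mu\lesssim t^{-1}H\operatorname{wid}_Q(e)\,\mu(Q).$$
Hence $\operatorname{wid}_Q(e)\ge\delta'$ for some $\delta'\in(0,\delta)$ depending only on $\delta$, $N$ and the data.

Call $Q$ *thin* if $\operatorname{wid}_Q(e)<\delta'$. By Lemma 3.2(3), each point of $G(R)$ lies in boundedly many thin subcubes of $R$.

Let $\mathcal C_e$ consist of the thin cubes $Q$ that are the only thin cube in $[Q,R]$ for some wide $R\supset Q$. If a chain with wide top contains a thin cube, then its largest thin cube belongs to $\mathcal C_e$. This gives the stated property.

It remains to prove the Carleson bound. Given a cube $P$, let $R_i$ be its maximal wide subcubes. The set
$$\Big(P\setminus\bigcup_iR_i\Big)\cup\bigcup_iG(R_i)$$
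has measure at least $\eta\mu(P)$. Fix $x$ in this set, and consider the cubes $Q\in\mathcal C_e$ with $x\in Q\subset P$. Between any two of them there is a wide cube, so at most one is not contained in some $R_i$. Boundedly many are contained in some $R_i$. Now apply Lemma 2.1. ∎

It suffices to prove Theorem C for small $\varepsilon$. Take $\delta=\kappa\varepsilon/8$, the corresponding $\delta'$, and $\varepsilon'=\delta'/4<\varepsilon$. Let $\mathcal C_1$ consist of the cubes that are not $\varepsilon'$-flat, together with the families $\mathcal C_e$ for $e$ in a finite $\delta'/8$-net of the unit sphere. This family is Carleson.

For $Q\notin\mathcal C_1$, fix a plane $V_Q$ with which $Q$ is $\varepsilon'$-flat. Flatness gives
$$|\xi|_Q\ge\tfrac\kappa2|\pi_Q\xi|-\varepsilon'|\xi|.\tag{5.1}$$
We claim that
$$[Q,R]\cap\mathcal C_1=\emptyset\quad\Longrightarrow\quad\|\pi_Q-\pi_R\|\le\varepsilon.\tag{5.2}$$
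Otherwise, since the dimensions agree, there is a unit vector $u\perp V_Q$ with $|\pi_Ru|>\varepsilon$. Then $|u|_R\ge3\delta$ by (5.1), while $\operatorname{wid}_Q(u)\le\varepsilon'$. The nearest net point $e$ has $|e|_R\ge\delta$ and $\operatorname{wid}_Q(e)\le\delta'/4+3\delta'/8<\delta'$. This contradicts Lemma 5.2.

### Step 3. The density rarely changes

On $\mathbb R^k$, $1\le k\le N$, we use tensor-product Daubechies wavelets, which are orthonormal, compactly supported and of class $C^2$ [Da]. Let $\Pi_j$ be the multiresolution projection at scale $16^{-j}$. We need the following standard properties.

- The kernel $\Pi_j(z,\cdot)$ has integral one and is supported in $B(z,C16^{-j})$. Its derivatives of order $r\le2$ are $O(16^{j(k+r)})$. In particular, $\Pi_j$ acts on finite measures and is dominated by the Hardy–Littlewood maximal operator.
- We have $\Pi_{j+1}-\Pi_j=\sum_{\psi\in\mathcal W_j}(\,\cdot\,,\psi)\psi$, where $\mathcal W_j$ consists of the wavelets of four consecutive dyadic scales. Each wavelet has integral zero.

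Fix a large constant $T=T(N)\ge20$, and assume $\varepsilon\le1/(10T)$. Put $a=a_{2T,\kappa/4}$. We will choose a small $\tau>0$ and a large $M$.

For $Q\subset Q_0$, let $A(Q)=\sum_{P\in[Q,Q_0]}a(P)^2$. Let $\mathcal C_2$ consist of the cubes with
$$\lfloor A(Q)/\tau\rfloor>\lfloor(A(Q)-a(Q)^2)/\tau\rfloor.$$
A chain $[Q,R]$ contains at most $1+\tau^{-1}\sum_{P\in[Q,R]}a(P)^2$ such cubes. So $\mathcal C_2$ is Carleson by Theorem 3.1. Along any chain that avoids $\mathcal C_2$, the sum of $a(P)^2$ is less than $\tau$.

Put $\mathcal C'=\mathcal C_1\cup\mathcal C_2$. For a cube $R\subset Q_0$ outside $\mathcal C'$, let
$$\mathcal T(R)=\{Q\subset R:[Q,R]\cap\mathcal C'=\emptyset\},\qquad\Theta(Q)=\frac{\mu(Q)}{\ell(Q)^k},\qquad k=\dim V_R.$$
Let $\mathcal S(R)$ be the family of maximal cubes in $\mathcal T(R)$ with $\Theta(Q)/\Theta(R)\notin[1/M,M]$.

**Lemma 5.3.** *For suitable $\tau$ and $M$, depending only on $N$ and the data, $\sum_{Q\in\mathcal S(R)}\mu(Q)\le\frac12\mu(R)$.*

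*Proof.* Implicit constants in this proof do not depend on $\tau$ or $M$. Normalize $\ell(R)=\mu(R)=1$. Write $\mathcal T=\mathcal T(R)$, $V=V_R\cong\mathbb R^k$ and $\pi=\pi_R$. Define
$$\sigma=\pi_*(\mu|_{4TB_R}),\qquad U_Q=B_V(\pi x_Q,4\ell(Q)).$$
Then $\pi(Q)\subset U_Q$, and $U_Q\subset U_P$ whenever $Q\subset P$.

*The projection does not fold.* Let $Q\in\mathcal T$ and $y\in4TB_R$, with $r=|y-x_Q|>\ell(Q)$. Take the largest $P\in[Q,R]$ with $\ell(P)\le r$. Then $r\le(4T+2)\ell(P)$. Flatness of $P$ and (5.2) give $\operatorname{dist}(y-x_Q,V)\le3\varepsilon r$. Hence $|\pi(y-x_Q)|\ge r/2$. Consequently
$$4TB_R\cap\pi^{-1}\big(B_V(\pi x_Q,T\ell(Q))\big)\subset2TB_Q.\tag{5.3}$$
In particular,
$$\mu(Q)\le\sigma(U_Q)\le\sigma(5U_Q)\lesssim\mu(Q).\tag{5.4}$$

*Testing $\sigma$.* Let $g\in C_c^2(B_V(\pi x_Q,T\ell(Q)))$. Restrict $(g\circ\pi,(\nabla g)\circ\pi)$ to $4TB_R$ and extend it by zero. We have $\operatorname{dist}(2TB_Q,X\setminus4TB_R)\ge\ell(Q)$. So by (5.3), this is a pair. Dividing it by $\|\nabla g\|_\infty+\ell(Q)\|\nabla^2g\|_\infty$ gives a $2T$-test pair for $Q$.

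Its mean $\xi$ lies in $V$, so $|\xi|_Q\ge\frac\kappa4|\xi|$ by (5.1) and (5.2). Hence $|\xi|\le a(Q)$. Combining this with (Div), we obtain
$$\Big|\int h\,d\sigma\Big|\lesssim a(Q)\mu(Q)\max_{r\le2}\ell(Q)^r\|\nabla^rh\|_\infty\tag{5.5}$$
for every $h\in C_c^2(B_V(\pi x_Q,T\ell(Q)/\sqrt N))$ with Lebesgue integral zero. We take $T$ large enough that all functions $h$ used below meet this support condition.

Split $\mathcal S(R)$ into $\mathcal S_-$, where $\Theta<1/M$, and $\mathcal S_+$, where $\Theta>M$. By the $5r$-covering lemma and (5.4), there are subfamilies $\mathcal S_\pm'$, each with pairwise disjoint balls $U_Q$, such that
$$\sum_{\mathcal S_\pm}\mu(Q)\le\sigma\Big(\bigcup_{\mathcal S_\pm}U_Q\Big)\lesssim\sum_{\mathcal S'_\pm}\Theta(Q)|U_Q|.\tag{5.6}$$

*Low density.* For $\mathcal S_-$, the right side of (5.6) is at most $|U_R|/M\lesssim1/M$.

*High density.* Let $\mathcal I$ be the set of wavelets $\psi\in\mathcal W_j$, $j\ge0$, whose support meets $U_P$ for some $P\in\mathcal T\cap\mathcal D_j$ with $\Theta(P)\le M$. Each $P$ accounts for boundedly many wavelets. By (5.5), each of them satisfies $|(\sigma,\psi)|^2\lesssim a(P)^2\Theta(P)\mu(P)$. Therefore the function
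$$u=\Pi_0\sigma+\sum_{\psi\in\mathcal I}(\sigma,\psi)\psi$$
satisfies
$$\|u\|_{L^2(V)}^2\lesssim1+M\sum_{P\in\mathcal T}a(P)^2\mu(P)\le1+M\tau.$$

Let $Q\in\mathcal S_+\cap\mathcal D_j$. All strict ancestors of $Q$ in $\mathcal T$ have $\Theta\le M$. Thus $\Theta(Q)\le16^kM$, and $\Pi_ju=\Pi_j\sigma$ on $U_Q$.

Let $\zeta\ge0$ be a standard bump supported in $2U_Q$, with integral one and $\zeta\gtrsim\ell(Q)^{-k}$ on $U_Q$. For $z\in U_Q$, apply (5.5) to $h=\Pi_j(z,\cdot)-\zeta$. Since $a(Q)\le\sqrt\tau$, for small $\tau$ we get
$$\Pi_j\sigma(z)\ge\int\zeta\,d\sigma-C\sqrt\tau\,\Theta(Q)\gtrsim\Theta(Q)>M.$$
So the maximal function of $u$ is $\gtrsim M$ on $U_Q$. By the $L^2$ maximal theorem, the right side of (5.6) for $\mathcal S_+$ is
$$\lesssim M\cdot M^{-2}\|u\|_2^2\lesssim M^{-1}+\tau.$$
Choose $M$ large and $\tau$ small. ∎

### Step 4. Conclusion

Call $R\subset Q_0$ a *root* if $R\notin\mathcal C'$ and either $R=Q_0$ or the parent of $R$ is in $\mathcal C'$. The trees $\mathcal T(R)$ of the roots partition the subcubes of $Q_0$ outside $\mathcal C'$. Starting from each root, apply the operation $\mathcal S$ repeatedly. Let $\mathcal C_3$ be the family of all cubes obtained.

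Fix a cube $P\subset Q_0$. By Lemma 5.3, the cubes of $\mathcal C_3\cap\mathcal T(R)$ that lie in $P$ have total measure at most $2\mu(P\cap R)$. Apart from the tree containing $P$, only trees whose roots lie strictly inside $P$ contribute. These roots have total measure $\lesssim\mu(P)$, because their parents belong to $\mathcal C'$. Hence $\mathcal C=\mathcal C'\cup\mathcal C_3$ is Carleson.

Suppose that $[Q,R]$ avoids $\mathcal C$. Then $Q$ and $R$ have the same smallest ancestor $S$ among the roots and the cubes of $\mathcal C_3$. Both $\Theta(Q)$ and $\Theta(R)$ are within a factor $M$ of $\Theta(S)$. Together with (5.2), this proves Theorem C. ∎

## 6. Proofs of Theorem B and Corollary D

*Proof of Theorem B.* Let $\mu$ and $\nu$ be admissible. Fix $Q_0$ and put $\rho(Q)=\nu(Q)/\mu(Q)$. Theorem C, with $\varepsilon=10^{-3}$, gives a $\mu$-Carleson family $\mathcal A$ for $\mu$ and a $\nu$-Carleson family $\mathcal B$ for $\nu$.

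The dimension of a flat cube does not depend on the measure. So $\rho$ changes by a bounded factor along any chain that avoids $\mathcal A\cup\mathcal B$. It also changes by a bounded factor from parent to child. Hence
$$\Big|\log\frac{\rho(Q)}{\rho(R)}\Big|\lesssim1+\#\big((\mathcal A\cup\mathcal B)\cap[Q,R]\big)\qquad(Q\subset R\subset Q_0).\tag{6.1}$$
By Lemma 2.2(b), it remains to show that $\mathcal A$ is also $\nu$-Carleson.

Fix $R\subset Q_0$. Let $n\geq 1$ be a fixed integer that is at least twice the $\mu$-Carleson constant of $\mathcal A$. Let $S_i$ be the maximal subcubes of $R$ with $\#(\mathcal A\cap[S_i,R])>n$, and put $E=R\setminus\bigcup_iS_i$. Then $\mu(E)\ge\mu(R)/2$. Define
$$\tilde\mu=\mu|_E+\sum_i\frac{\mu(S_i)}{\nu(S_i)}\,\nu|_{S_i}.$$
We have $\tilde\mu(Q)=\mu(Q)$ for every $Q\subset R$ that is not strictly inside some $S_i$. The ratio $\nu(Q)/\tilde\mu(Q)$ is constant over the subcubes of each $S_i$.

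Thus $\tilde\mu$ is dyadically doubling. By (6.1), the measures $\tilde\mu,\nu$ satisfy Lemma 2.2(b) on $R$ with the family $\mathcal B$ alone, and with uniform constants. Since $\tilde\mu(E)\ge\tilde\mu(R)/2$, we conclude that $\nu(E)\gtrsim\nu(R)$.

Each point of $E$ lies in at most $n$ cubes of $\mathcal A$ inside $R$. Lemma 2.1, applied to $\nu$, shows that $\mathcal A$ is $\nu$-Carleson. ∎

*Proof of Corollary D.* Let $\mu$ be admissible on $X$. Suppose that $Q$ is $\varepsilon$-flat with a plane of dimension $k$. The covering number of $B_Q$ at scale $10\varepsilon\ell(Q)$ is then comparable to both $\varepsilon^{-k}$ and $\varepsilon^{-s}$, with constants independent of $\varepsilon$. So $|k-s|\lesssim1/\log(1/\varepsilon)$.

By Lemma 5.1, $\varepsilon$-flat cubes exist for every $\varepsilon$. Hence $s$ is an integer, and for a fixed small $\varepsilon$ every flat cube has $k=s$.

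Theorem C now shows that $\mu(Q)/\mathcal H^s(Q)$ satisfies Lemma 2.2(b), with $\mu$ in the role of $\nu$. Thus $\mu\in A_\infty(\mathcal H^s|_X)$. By Lemma 2.3, $\mathcal H^s|_X$ and every measure in its $A_\infty$ class are admissible.

Finally, Lemma 5.1 applied to $\mathcal H^s|_X$ is the bilateral weak geometric lemma. For Ahlfors regular sets, this condition is equivalent to uniform rectifiability [DS, Theorem I.2.4]. ∎

## References

[AM] G. Alberti, A. Marchese, On the differentiability of Lipschitz functions with respect to measures in the Euclidean space, *Geom. Funct. Anal.* 26 (2016).

[Az] J. Azzam, Poincaré inequalities and uniform rectifiability, *Rev. Mat. Iberoam.* 37 (2021).

[BB] A. Björn, J. Björn, *Nonlinear Potential Theory on Metric Spaces*, EMS, 2011.

[BBK] J. Björn, S. Buckley, S. Keith, Admissible measures in one dimension, *Proc. Amer. Math. Soc.* 134 (2006).

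[Bj] J. Björn, Poincaré inequalities for powers and products of admissible weights, *Ann. Acad. Sci. Fenn. Math.* 26 (2001).

[BO] D. Bate, T. Orponen, Quantitative absolute continuity of planar measures with two independent Alberti representations, *Calc. Var. PDE* 59 (2020).

[Bu] S. Buckley, Summation conditions on weights, *Michigan Math. J.* 40 (1993).

[CF] R. Coifman, C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, *Studia Math.* 51 (1974).

[Ch] J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, *Geom. Funct. Anal.* 9 (1999).

[Da] I. Daubechies, *Ten Lectures on Wavelets*, SIAM, 1992.

[DGPR] G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael–Simon inequality, arXiv:2609.34573.

[DMMPR] G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti, F. Rindler, On the converse of Pansu's theorem, arXiv:2211.06081.

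[DR] G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free measures and applications, *Ann. of Math.* 184 (2016).

[DS] G. David, S. Semmes, *Analysis of and on Uniformly Rectifiable Sets*, AMS, 1993.

[EB] S. Eriksson-Bique, Alternative proof of Keith–Zhong self-improvement and connectivity, *Ann. Acad. Sci. Fenn. Math.* 44 (2019).

[FKP] R. Fefferman, C. Kenig, J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations, *Ann. of Math.* 134 (1991).

[FKS] E. Fabes, C. Kenig, R. Serapioni, The local regularity of solutions of degenerate elliptic equations, *Comm. PDE* 7 (1982).

[FO] K. Fässler, T. Orponen, Metric currents and the Poincaré inequality, *Calc. Var. PDE* 58 (2019).

[GLY] L. Grafakos, L. Liu, D. Yang, Vector-valued singular integrals and maximal functions on spaces of homogeneous type, *Math. Scand.* 104 (2009).

[HK] T. Hytönen, A. Kairema, Systems of dyadic cubes in a doubling metric space, *Colloq. Math.* 126 (2012).

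[HKM] J. Heinonen, T. Kilpeläinen, O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Dover, 2006.

[Je] D. Jerison, The Poincaré inequality for vector fields satisfying Hörmander's condition, *Duke Math. J.* 53 (1986).

[Ke] S. Keith, Modulus and the Poincaré inequality on metric measure spaces, *Math. Z.* 245 (2003).

[KZ] S. Keith, X. Zhong, The Poincaré inequality is an open ended condition, *Ann. of Math.* 167 (2008).

[Me] A. Merlo, On the WALA conjecture, Alberti representations and applications, arXiv:2605.29804.

[Sc] A. Schioppa, Poincaré inequalities for mutually singular measures, arXiv:1403.5121.
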